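\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,indentfirst}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{conv}[prop]{Convention}

\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\tf}{\tilde f}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Scope of Ornstein Theory for Continuous Amenable Groups}
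\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Ornstein--Weiss classification of Bernoulli actions does not extend to all unimodular amenable groups: there is such a group whose free Bernoulli actions are all isomorphic. The classification does hold whenever the identity component is not compact. For these groups we also prove the weak Pinsker theorem, and we prove a relative form of it for every unimodular amenable group.
\end{abstract}

\section{Introduction}

\subsection{Bernoulli Flows}

Ornstein proved that there is exactly one Bernoulli flow of each entropy $t\in(0,\infty]$, that non-trivial factors of Bernoulli flows are Bernoulli, and that an ergodic flow of positive entropy has a Bernoulli factor of full entropy (see \cite{Or}). The Bernoulli flow of infinite entropy is the translation flow of a Poisson process. Hence the Bernoulli flows can be described, without mentioning entropy, as the non-trivial factors of a Poisson process.

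Much later, Austin \cite{Au} proved the weak Pinsker theorem: an ergodic transformation is the product of a Bernoulli shift and a transformation of arbitrarily small entropy. By a theorem of Fieldsteel \cite{Fi}, the same then holds for flows.

Ornstein and Weiss \cite{OW} carried Ornstein's theorems over to all discrete amenable groups, and to a class of continuous ones, which they call groups with good entropy theory. These groups are unimodular, but a further hypothesis is imposed. The difficulty is that a continuous group can produce entropy by itself, since two nearby points of one orbit may be pulled apart by conjugation.

This leaves two questions. Does the classification of Bernoulli actions hold for every unimodular amenable group? And does the weak Pinsker theorem, which Austin proved also for countable amenable groups, hold for continuous groups other than $\bR$? We know of no earlier answer to the first question, nor to the second, even for $\bR^2$.

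\subsection{Main Results}

Let $G$ be a locally compact, second countable, non-compact, unimodular, and amenable group, with Haar measure $\la$. The {\em Poisson action} $\Pi$ is the action of $G$ on the Poisson process on $G\times[0,\infty)$ with intensity $\la\times\mathrm{Lebesgue}$, in which $g$ moves a point $(\ga,r)$ to $(\ga g^{-1},r)$. It is free and mixing, and it is isomorphic to the product of countably many copies of itself.

\begin{defn} An action of $G$ is {\em Bernoulli} if it is a factor of $\Pi$.
\end{defn}

For the groups treated in \cite{OW}, the free Bernoulli actions are classified by entropy, and every value in $(0,\infty]$ occurs. Our first theorem shows that this fails in general, however entropy is defined.

\begin{thm} \label{thm:collapse} There is a non-compact, totally disconnected, unimodular, and amenable group with the following properties.
\begin{enumerate}
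\item Every free Bernoulli action is isomorphic to $\Pi$.
\item $\Pi$ is a factor of every free probability-preserving action.
\end{enumerate}
\end{thm}

For this group, no isomorphism invariant separates two free Bernoulli actions. Moreover, an invariant that is infinite on $\Pi$, and that does not increase when passing to a factor, is infinite on every free action.

The positive results use an entropy $h(X)$ that is defined for every $G$. It is the relative entropy of $Y\times X$ over $Y$, computed on a cross-section of an auxiliary free action $Y$ (Definition \ref{defn:entropy}). For discrete groups it is the usual entropy. For sets $W,F\subset G$, put
\[
W_F=\bigcap_{u\in F}u^{-1}Wu .
\]

\begin{defn} \label{defn:tame} The group $G$ is {\em tame} if, for every compact $K\subset G$, every neighborhood $W$ of $1$, and every $\de>0$, there is a compact $F\subset G$ such that
\[
\la(KF)<(1+\de)\la(F)\qquad\text{and}\qquad \la(W_F)>e^{-\de\la(F)} .
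\]
\end{defn}

Discrete amenable groups are tame, and so are the groups with zero self entropy of \cite{OW,Av}. We shall prove that $G$ is tame whenever its identity component $G^0$ is not compact.

\begin{thm} \label{thm:tame} Suppose that $G^0$ is not compact or, more generally, that $G$ is tame. Then
\begin{enumerate}
\item For every $t\in(0,\infty]$ there is a free Bernoulli action $B_t$ of entropy $t$. Every free Bernoulli action is isomorphic to exactly one $B_t$.
\item If $X$ is a free ergodic action with $h(X)>0$, and $\ep>0$, then $X\cong Y\times B_t$ for some $t>0$ and some free action $Y$ with $h(Y)<\ep$.
\item Every free ergodic action $X$ with $h(X)>0$ has $B_{h(X)}$ as a factor.
\end{enumerate}
\end{thm}

For groups with good entropy theory, the counterparts of the first and third statements are due to Ornstein and Weiss. Our proof does not use their isomorphism theory. It obtains both statements from the second, which is the weak Pinsker theorem. The relative form of that statement needs no hypothesis on the group.

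\begin{thm} \label{thm:relative} Let $G$ be any non-compact unimodular amenable group. Let $X$ be an ergodic action with a free factor $Y_0$, and let $\ep>0$. Then there are a factor $Y$ of $X$ that contains $Y_0$, and a (possibly trivial) Bernoulli action $B$, such that $h(Y|Y_0)<\ep$ and $X$ is isomorphic to $Y\times B$ over $Y$.
\end{thm}

\subsection{Organization}

We follow the method of Avni \cite{Av}. If a factor contains a cross-section, then the extensions of this factor are the same as the extensions of a single transformation, and relative entropy is preserved by the correspondence. Theorems about $\bZ$ thus become relative theorems about $G$. This is explained in Section \ref{sec:cross}.

To get absolute theorems, the factor that contains the cross-section must have small entropy. Such factors need not exist, and Section \ref{sec:small} constructs them for tame groups. We first find one free action of zero entropy, and then copy it into a given action by successive approximations.

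In Section \ref{sec:bernoulli} we prove Theorems \ref{thm:tame} and \ref{thm:relative}. The isomorphism theorem is obtained by splitting a Bernoulli action into two factors and replacing each of them in turn, while the other holds the cross-section. In Section \ref{sec:collapse} we prove Theorem \ref{thm:collapse}, using a group of automorphisms of a tree. Section \ref{sec:remarks} says what remains open.

\subsection{Sources}

The transfer of relative entropy along an orbit equivalence is due to Rudolph and Weiss \cite{RW}, and was developed by Danilenko \cite{Da}. Avni \cite{Av} brought it to continuous groups, and Austin \cite{Au} used it for countable amenable groups. Changing two factors in turn is an idea of Bowen \cite{Bo} and Seward \cite{Se}. The random patterns in Lemma \ref{lem:leaves} are a version of Matheron's dead leaves model. Wilkens \cite{Wi} proved that Poisson point processes on a non-discrete, non-compact group are isomorphic to each other and to their products; our concern is with arbitrary free factors.

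The sorting argument in Section \ref{sec:collapse} comes from Vershik's theory of decreasing sequences of partitions \cite{Ve}. There it is known that Bernoulli sequences become standard when the branching numbers grow fast enough; see also Heicklen \cite{He}. What we add is that such sequences are the cross-sections of actions of a unimodular amenable group, so that this phenomenon is a failure of Ornstein theory. We give a direct proof of what we need.

\section{Entropy Relative to a Cross Section} \label{sec:cross}

\subsection{Cross Sections}

\begin{conv} The group $G$ is locally compact, second countable, non-compact, unimodular, and amenable. Actions are Borel actions on standard probability spaces that preserve the measure. They are not assumed to be ergodic or free. We discard invariant null sets without comment, and identify factors with invariant sigma-algebras. Partitions are finite unless we say otherwise.
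\end{conv}

Let $(Y,m)$ be a free ergodic action. A {\em cross-section} is a Borel set $S\subset Y$ for which there are a neighborhood $V$ of $1$ and a compact $C\supset V$ such that $CS=Y$ and $(g,s)\mapsto gs$ is one-to-one on $V\times S$. We recall the following facts from \cite[Theorem 4.2, Proposition 4.3]{KPV}. Cross-sections exist. There is a finite measure $\mu$ on $S$ such that
\begin{equation} \label{eq:product}
m(\{gs : (g,s)\in E\})=(\la\times\mu)(E)
\end{equation}
for every Borel $E\subset G\times S$ on which $(g,s)\mapsto gs$ is one-to-one. The orbit relation on $S$ has countably infinite classes, preserves $\mu$, and is ergodic and amenable.

By \cite{CFW}, this relation is the orbit relation of a transformation $T$. By Dye's theorem, $T$ can be chosen to have finite entropy. Define $\al_n:S\to G$ by $T^ns=\al_n(s)s$.

Choose Borel maps $c:Y\to C$ and $s:Y\to S$ with $y=c(y)s(y)$, such that $c(vs)=v$ for $v\in V$ and $s\in S$. The {\em cell} of $s\in S$ is $C_s=\{g : c(gs)=g\}$. Then $V\subset C_s\subset C$, and
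\begin{equation} \label{eq:cells}
G=\bigsqcup_{n\in\bZ}C_{T^ns}\,\al_n(s).
\end{equation}
A compact subset of $G$ meets only finitely many of these sets.

Let $p:Z\to Y$ be an extension. The set $Z_S=p^{-1}(S)$ carries a measure defined as in (\ref{eq:product}), and the transformation $T_Zz=\al_1(pz)z$, which extends $T$. We can recover $Z$ as the set of pairs $(g,z)$ with $z\in Z_S$ and $g\in C_{pz}$. To apply $a\in G$ to such a pair, write $ag=g'\al_n(pz)$ according to (\ref{eq:cells}); the result is $(g',T_Z^nz)$.

This rule makes sense for any extension of $(S,T)$, and it preserves the measure because $G$ is unimodular (compare \cite[Proposition 8.3]{BHI}). Therefore $Z\mapsto Z_S$ is an equivalence between the extensions of $Y$ and the extensions of $(S,T)$. It respects isomorphisms over the base, intermediate factors, fiber products, and ergodicity.

\subsection{Entropy}

\begin{defn} The {\em relative entropy} of $Z$ over the free ergodic action $Y$ is
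\[
h(Z|Y)=\mu(S)\,h(T_Z|T),
\]
where $h(T_Z|T)$ is the usual relative entropy, for the normalized measures.
\end{defn}

\begin{lem} \label{lem:relative} The number $h(Z|Y)$ does not depend on $S$ and $T$. If $Y'$ is an ergodic extension of $Y$, then
\begin{enumerate}
\item $h(Y'\times_YZ\,|\,Y')=h(Z|Y)$ for every extension $Z$ of $Y$.
\item $h(Z|Y)=h(Z|Y')+h(Y'|Y)$ for every extension $Z$ of $Y'$.
\end{enumerate}
\end{lem}

\begin{proof} Relative entropy is invariant under a change of orbits that is measurable with respect to the base \cite{RW,Da}. (For non-ergodic $Z$, apply this to the ergodic components.) Hence the choice of $T$ does not matter.

Let $S'$ be another cross-section, with measure $\mu'$. By Fubini's theorem, there are a set $A\subset S$ of positive measure and a one-to-one Borel map $\phi:A\to S'$ of the form $\phi(s)=\ga(s)s$. If $V'$ is a small neighborhood of $1$, then (\ref{eq:product}) and unimodularity give
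\[
\la(V')\mu'(\phi A)=m(V'\phi(A))=\int_A\la(V'\ga(s))\,d\mu=\la(V')\mu(A).
\]
The same holds for subsets of $A$, so $\phi$ preserves the measure. It lifts to $Z$, and it identifies the orbits of the transformations induced on $A$ and on $\phi A$. By Abramov's formula for induced transformations and the previous paragraph, $S$ and $S'$ give the same number.

For the last two claims, use the cross-section $Y'_S$ of $Y'$ and the transformation $T_{Y'}$. The claims are then standard properties of the relative entropy of transformations.
\end{proof}

\begin{defn} \label{defn:entropy} The {\em entropy} of an action $X$ is $h(X)=h(Y\times X|Y)$, where $Y$ is any free ergodic action.
\end{defn}

Since $\Pi$ is mixing, $\Pi\times Y$ is ergodic, and Lemma \ref{lem:relative} gives
\[
h(Y\times X|Y)=h(\Pi\times Y\times X\,|\,\Pi\times Y)=h(\Pi\times X|\Pi).
\]
So the choice of $Y$ does not matter. If $Y$ is a free ergodic factor of $Z$, then the same lemma, applied to $\Pi\times Z\to\Pi\times Y\to\Pi$, gives
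\begin{equation} \label{eq:chain}
h(Z)=h(Y)+h(Z|Y).
\end{equation}

Once $Y$, $S$, and $T$ are chosen, $(Y\times X)_S$ is the product space $S\times X$, with the transformation $(s,x)\mapsto(Ts,\al_1(s)x)$. A partition $P$ of $X$ is also a partition of $S\times X$. Its entropy relative to $S$, multiplied by $\mu(S)$, is
\begin{equation} \label{eq:fiber}
h(X,P)=\inf_n\frac1n\int_S H\Big(\bigvee_{i=0}^{n-1}\al_i(s)^{-1}P\Big)\,d\mu(s).
\end{equation}
The infimum is a limit, and $h(X)=\sup_Ph(X,P)$. We have
\begin{equation} \label{eq:rokhlin}
h(X,P)\le h(X,Q)+\mu(S)H(P|Q).
\end{equation}
It follows from these formulas that entropy does not increase under factor maps. It is subadditive for countable joinings, and additive for countable products.

\subsection{Bernoulli Extensions}

An extension of a transformation $(S,T)$ is {\em relatively Bernoulli} if it is isomorphic, over $S$, to the product of $S$ with a Bernoulli shift. The shift is allowed to be trivial or to have infinite entropy. We use the following theorems of Ornstein \cite{Or}, Thouvenot \cite{Th} (see also \cite{Ki}), and Austin \cite[Theorem A]{Au}.

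\begin{thm} \label{thm:Z} Let $(S,T)$ be an ergodic transformation of finite entropy.
\begin{enumerate}
\item Two relatively Bernoulli extensions of $S$ with the same relative entropy are isomorphic over $S$.
\item An intermediate factor of a relatively Bernoulli extension of $S$ is relatively Bernoulli over $S$.
\item An ergodic extension of $S$ is relatively Bernoulli over intermediate factors whose entropy relative to $S$ is arbitrarily small.
\end{enumerate}
\end{thm}

The second statement is usually given for finite entropy, and the general case follows from it. Indeed, an intermediate factor of finite relative entropy has a finite relative generator. This generator is a limit of partitions that involve only a finite-entropy part of the Bernoulli shift, and limits of relatively finitely determined partitions are relatively finitely determined \cite{Th}. An intermediate factor of infinite relative entropy is, by the third statement, the product of one of finite relative entropy and a Bernoulli shift.

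\begin{prop} \label{prop:exchange} Let $Y$ be a free ergodic action, and let $S,T$ be as above, with $T$ of finite entropy. If $B$ is a Bernoulli action, then $(Y\times B)_S$ is relatively Bernoulli over $S$. Consequently,
\begin{enumerate}
\item If $B,B'$ are Bernoulli and $h(B)=h(B')$, then $Y\times B\cong Y\times B'$ over $Y$.
\item $h(\Pi)=\infty$, and every non-trivial Bernoulli action has positive entropy.
\end{enumerate}
\end{prop}

\begin{proof} For $(s,x)\in S\times\Pi$, consider the part of the configuration $x$ that lies in $C_s\times[0,\infty)$. Given $s$, its distribution has no atoms. So it can be encoded, measurably in $s$, by a variable $\xi(s,x)$ that is uniformly distributed in $[0,1]$.

The variable $\xi(T^ns,\al_n(s)x)$ encodes the part of $x$ that lies over $C_{T^ns}\al_n(s)$. By (\ref{eq:cells}), given $s$, these variables are independent and determine $x$. Hence $S\times\Pi$ is the product of $S$ with the shift on $[0,1]^{\bZ}$. Now apply the first two parts of Theorem \ref{thm:Z}.
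\end{proof}

\section{Factors of Small Entropy} \label{sec:small}

\subsection{Tame Groups}

If $G$ is discrete, Definition \ref{defn:tame} reduces to the F\o lner condition. If $G$ has zero self entropy in the sense of \cite{Av}, then, for sufficiently invariant $F$, a fixed compact neighborhood of $1$ is a union of $e^{o(\la(F))}$ sets $A$ with $AA^{-1}\subset W_F$. One of these sets has measure at least $e^{-o(\la(F))}$, so $G$ is tame.

\begin{prop} \label{prop:connected} If $G^0$ is not compact, then $G$ is tame.
\end{prop}

\begin{proof} Suppose first that $G$ is a Lie group with finitely many components. Let $D$ be a compact symmetric neighborhood of $1$ that generates $G$, and put
\[
a(R)=\log\max_{u\in D^R}\|\Ad u\| .
\]
If $F\subset D^R$, then $W_F$ contains the exponential of a ball of radius $\rho e^{-a(R)}$, where $\rho$ depends only on $W$. So it is enough to find compact sets $F_n\subset D^{R_n}$ with
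\begin{equation} \label{eq:folner}
\la(D^nF_n)<(1+1/n)\la(F_n)
\end{equation}
and $a(R_n)=o(\la(F_n))$. Note that (\ref{eq:folner}) implies $\la(F_n)\to\infty$.

Take any compact set that satisfies (\ref{eq:folner}), and join two of its points $u,u'$ if $D^nu$ meets $D^nu'$. The resulting graph has finitely many components. They are compact, and their left multiples by $D^n$ are disjoint. So one component satisfies (\ref{eq:folner}). Translate it on the right so that it contains $1$, and call it $F_n$.

If $1=u_0,\ldots,u_k$ is a shortest path in $F_n$, then the sets $D^nu_{2i}$ are disjoint. Hence $k\la(D^n)\le4\la(F_n)$. Since $u_k\in D^{2nk}$, we can take
\[
R_n\le 8n\la(F_n)/\la(D^n).
\]
If $G$ has exponential growth, then $R_n=o(\la(F_n))$, and we use $a(R)\le a(1)R$. Otherwise, all eigenvalues of all the maps $\Ad u$ have modulus one \cite{Gu,Je}. The joint spectral radius of a bounded set of matrices can be computed from the spectral radii of products \cite{BW}, so in this case $a(R)=o(R)$. Since $G$ is not compact, $\la(D^n)$ grows at least linearly, and $R_n=O(\la(F_n))$. In both cases, $a(R_n)=o(\la(F_n))$.

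Now let $G$ be general. Choose a compact open subgroup $U$ of $G/G^0$, and let $G_1$ be its preimage in $G$. By the Gleason--Yamabe theorem, $G_1$ has arbitrarily small compact normal subgroups whose quotients are Lie groups with finitely many components. These quotients are non-compact, unimodular, and amenable, so they are tame. Taking preimages, we get that $G_1$ is tame.

Let $K,W,\de$ be given, and cover the image of $K$ in $G/G^0$ by cosets $k_1U,\ldots,k_qU$. Take an almost invariant probability density on the amenable group $G/G^0$, average it over $U$ on the left, and push it to the discrete space $G/G_1$. A suitable level set of the result is a finite $U$-invariant set $\bar E$ with $\sum_i|k_i\bar E\setminus\bar E|<\de|\bar E|$. Since $K\bar E\subset\bigcup_ik_i\bar E$, we get $|K\bar E|<(1+\de)|\bar E|$.

Let $E,E^+\subset G$ be sets of representatives for $\bar E$ and $K\bar E$. Let $F_1\subset G_1$ satisfy Definition \ref{defn:tame} for the compact set $K_1=G_1\cap(E^+)^{-1}KE$, the neighborhood $W_E\cap G_1$, and $\de$. Put $F=EF_1$. Then $\la(F)=|E|\la(F_1)$ and $KF\subset E^+K_1F_1$, so $\la(KF)<(1+\de)^2\la(F)$. Finally, $W_F=(W_E)_{F_1}$ has measure greater than $e^{-\de\la(F)}$.
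\end{proof}

We shall use tameness in a slightly different form. For a symmetric compact set $K\ni1$, let $\partial_KF$ be the set of $u\in G$ such that $Ku$ meets both $F$ and its complement. Let $F'$ satisfy Definition \ref{defn:tame} for $K^2$, $W_K$, and $\de$, and put $F=KF'$. Then $\partial_KF\subset K^2F'\setminus F'$ and $W_F=(W_K)_{F'}$. Therefore
\begin{equation} \label{eq:tame}
\la(\partial_KF)<\de\la(F),\qquad \la(W_F)>e^{-\de\la(F)},\qquad \la(F)\ge\la(K).
\end{equation}
After a right translation, we may also assume that $1\in F$.

\subsection{Observables}

Let $\Om=\{\om\in L_\infty(G):0\le\om\le1\}$, with the weak-$*$ topology. This is a compact space, and $G$ acts on it continuously by $(g\om)(a)=\om(ag)$. Fix a dense sequence $\psi_j$ in the unit ball of $L_1(G)$, and metrize $\Om$ by
\[
d(\om,\om')^2=\sum_j2^{-j}\Big|\int\psi_j\,(\om-\om')\,d\la\Big|^2 .
\]
Two elements of $\Om$ that agree on a large enough compact set are close, uniformly. Let $\cM$ be the compact space of invariant probability measures on $\Om$. For $\nu\in\cM$, we write $h(\nu)$ and $h(\nu,P)$ for the entropies of $(\Om,\nu)$.

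\begin{defn} An {\em observable} on an action $X$ is a Borel function $f:X\to[0,1]$. It defines an equivariant map $\pi_f:X\to\Om$ by $\pi_f(x)(a)=f(ax)$. We write $\law(f)\in\cM$ for the distribution of $\pi_f$, and put $h(f)=h(\law(f))$. For two observables on the same action,
\[
\dist(f,f')^2=\int d(\pi_fx,\pi_{f'}x)^2\,dx=\sum_j2^{-j}\|\psi_j*(f-f')\|_2^2,
\]
where $(\psi*f)(x)=\int\psi(a)f(ax)\,d\la(a)$.
\end{defn}

The metric $\dist$ is complete, because a Cauchy sequence converges to any of its weak limit points in $L_2(X)$. If $\dist(f,f')$ is small, then $\law(f)$ and $\law(f')$ are close, uniformly. The function $f$ is a limit in $L_2$ of functions $\psi*f$, so it is measurable with respect to $\pi_f$. In particular, if $f$ is one-to-one, then $X\cong(\Om,\law(f))$.

A partition of $\Om$ is {\em $\nu$-regular} if the boundaries of its parts are $\nu$-null. Given countably many measures, there are partitions of arbitrarily small mesh that are regular for all of them.

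\begin{lem} \label{lem:semi} Let $\nu\in\cM$.
\begin{enumerate}
\item If $P$ is $\nu$-regular, then $h(\cdot,P)$ is upper semicontinuous at $\nu$.
\item If the mesh of $P_k$ tends to $0$, then $h(\nu)=\lim_kh(\nu,P_k)$.
\item There are open sets $\cU_k\subset\cM$, each containing all the measures that define free actions, such that every joining of actions $(\Om,\nu_k)$, with $\nu_k\in\cU_k$ for all $k$, is free.
\end{enumerate}
\end{lem}

\begin{proof} For every $n$ and $s$, the partition in (\ref{eq:fiber}) is $\nu$-regular, so its entropy is continuous at $\nu$. The first claim follows by bounded convergence. The second follows from (\ref{eq:rokhlin}), since $H(P|P_k)\to0$ for every $P$.

For the third, write $G\setminus\{1\}$ as an increasing union of compact sets $J_k$. The set of points of $\Om$ that are fixed by some element of $J_k$ is closed. Let $\cU_k$ consist of the measures that give this set mass less than $1/k$. In a joining, the probability that the stabilizer meets $J_j$ is less than $1/k$ for all $k\ge j$, so it is zero.
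\end{proof}

\subsection{An Action of Zero Entropy}

\begin{lem} \label{lem:leaves} Suppose that $G$ is tame and that $\nu\in\cM$ is ergodic. There are ergodic measures $\nu_n\to\nu$ such that $h(\nu_n,P)\to0$ for every $\nu$-regular partition $P$.
\end{lem}

\begin{proof} Let $S,T,C$ be the data used in (\ref{eq:fiber}). Choose symmetric compact neighborhoods $W_n$ of $1$ that decrease to $\{1\}$. Choose symmetric compact sets $K_n\supset W_n^4$ with $\la(K_n)\ge n^2$, such that every compact set is contained in all but finitely many of them. Let $F_n\ni1$ satisfy (\ref{eq:tame}) for $K_n$, $W_n$, and $\de=n^{-2}$. By the mean ergodic theorem, there are Borel functions $\om_n\in\Om$ such that
\begin{equation} \label{eq:generic}
\frac1{\la(F_n)}\int_{F_n}\de_{u\om_n}\,d\la(u)\longrightarrow\nu .
\end{equation}
We omit the index $n$ from $K,W,F,\om$.

{\em The measures.} By cutting intervals out of $[0,\infty)$, we get from $x\in\Pi$ independent Poisson processes $\Pi^1,\ldots,\Pi^{n^2}$ on $G$, each of intensity $\la/(n\la(F))$. Let $j$ be the first index for which $\Pi^j$ meets $F^{-1}$. If there is such a $j$, and $\Pi^j\cap F^{-1}$ is a single point $\ga$, put $u(x)=\ga^{-1}$. Otherwise, $u(x)$ is undefined, and this has probability at most $e^{-n}+1/n$. When it is defined, $u(x)$ is uniformly distributed in $F$.

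Let $f(x)=\om(u(x))$, with $f(x)=0$ if $u(x)$ is undefined, and let $\nu_n=\law(f)$. This measure is ergodic, because $\Pi$ is.

Call $x$ {\em good} if $u(x)$ is defined and none of the processes has a point in $(\partial_KF)^{-1}$. The expected number of such points is less than $1/n$, so the probability of being good tends to $1$. If $x$ is good, then $u(ax)=au(x)$ for all $a\in K$. Hence $\pi_f(x)$ agrees with $u(x)\om$ on $K$. By (\ref{eq:generic}), $\nu_n\to\nu$.

{\em The entropy.} The set $N=W_F$ is a symmetric neighborhood of $1$ that is contained in $W$. A maximal family of disjoint sets $Nc$, with $c\in C$, has at most $\la(WC)/\la(N)$ members, and the corresponding sets $N^2c$ cover $C$. So there is a Borel partition $\cA$ of $C$ such that
\[
AA^{-1}\subset N^4\quad\text{for }A\in\cA,\qquad \log|\cA|\le\la(F)/n^2+O(1).
\]

Define a countable partition $Q$ of $S\times\Pi$ as follows. For every $j$ and every point of $\Pi^j$ in $C_s$, record $j$ and the part of $\cA$ that contains the point. The expected number of records is at most $\theta=n\la(C)/\la(F)$, and $\theta\le\la(C)/n$. The entropy of the number of records therefore tends to $0$, and
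\[
H(Q)\le o(1)+\theta\log(n^2|\cA|)\longrightarrow0 .
\]

Consider the factor of $S\times\Pi$ that is generated by $S$ and $Q$. By (\ref{eq:cells}), every point $\ga$ of $\Pi^j$ has the form $c\,\al_i(s)$ with $c\in C_{T^is}$. Replace $c$ by a fixed representative of its part in $\cA$. This moves $\ga$ to a point $\ga'\in N^4\ga$. The moved processes, counted with multiplicity, are measurable with respect to our factor. Let $u'(s,x)$ be defined from them in the same way as $u(x)$.

If one of $\ga^{-1},\ga'^{-1}$ lies in $F$, then $\ga'^{-1}\in W^4\ga^{-1}$, by the definition of $N$. So if exactly one of them lies in $F$, then $\ga^{-1}\in\partial_KF$. It follows that, for good $x$, the element $u'(s,x)$ is defined and lies in $W^4u(x)$.

Put $q(s,x)=u'(s,x)\om$, with an arbitrary fixed value where $u'$ is undefined. Since $W^4$ shrinks to $\{1\}$, we get that $d(q,\pi_f)\to0$ in probability. Since $\nu_n\to\nu$ and $P$ is $\nu$-regular, $q$ and $\pi_f$ lie in the same part of $P$ with probability tending to $1$. Therefore
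\[
h(\nu_n,P)\le\mu(S)\big(H(Q)+H(\pi_f^{-1}P\,|\,q^{-1}P)\big)\longrightarrow0 . \qedhere
\]
\end{proof}

\begin{prop} \label{prop:zero} A tame group has a free ergodic action of zero entropy.
\end{prop}

\begin{proof} We first show that an open set $\cV_0\subset\cM$ that contains an ergodic measure also contains a measure of zero entropy. Suppose that $\cV_{k-1}$ is open and contains an ergodic $\nu$. Take $\nu_n$ from Lemma \ref{lem:leaves}, and a partition $P_k$ of mesh less than $1/k$ that is regular for $\nu$ and for all the $\nu_n$. For large $n$, we have $\nu_n\in\cV_{k-1}$ and $h(\nu_n,P_k)<1/k$. By Lemma \ref{lem:semi}, such a $\nu_n$ has an open neighborhood $\cV_k$, with closure in $\cV_{k-1}$, on which $h(\cdot,P_k)<1/k$. The intersection of the $\cV_k$ is not empty, and its elements have zero entropy by the same lemma.

Each of the sets $\cU_k$ of Lemma \ref{lem:semi} contains the law of a one-to-one observable on $\Pi$, which is ergodic. So it contains a measure of zero entropy. The product of these actions is free and has zero entropy. By (\ref{eq:fiber}) and the concavity of $H$, almost every ergodic component of the product has zero entropy too.
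\end{proof}

\subsection{Copying into a Given Action}

In this subsection $G$ is tame, $X$ is a free ergodic action, and $\ep>0$ is fixed. We regard observables on $X$ also as observables on its extensions.

\begin{defn} An observable $f$ on $X$ is {\em $r$-good} if there is an observable $\tf$, on some extension of $X$, with $h(\tf)<\ep$ and $\dist(f,\tf)<r$.
\end{defn}

\begin{lem} \label{lem:good} Let $\nu\in\cM$ satisfy $h(\nu)<\ep$, and let $r>0$. There is a neighborhood $\cV$ of $\nu$ such that every observable on $X$ with law in $\cV$ is $r$-good.
\end{lem}

\begin{proof} Let $Y$ be the action of Proposition \ref{prop:zero}, and use its cross-section in (\ref{eq:fiber}). Choose a $\nu$-regular partition $P$ so fine that $d(g\om,g\om')<r/2$ whenever $g\in C$ and $\om,\om'$ lie in the same part. By Lemma \ref{lem:semi}, $h(\cdot,P)<\ep$ on a neighborhood $\cV$ of $\nu$.

Suppose that $\law(f)\in\cV$. Let $Z$ be the intermediate factor of $Y\times X\to Y$ for which $Z_S$ is generated by $S$ and $\pi_f^{-1}P$. By (\ref{eq:chain}),
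\[
h(Z)=h(Y)+h(\law(f),P)<\ep .
\]
Fix a point in each part of $P$. Let $\om(y,x)$ be the chosen point in the part that contains $\pi_f(c(y)^{-1}x)$, and put $q(y,x)=c(y)\,\om(y,x)$. Then $q$ is $Z$-measurable, and $d(q,\pi_f)<r/2$ everywhere.

Let $\tf=E(f|Z)$, so that $h(\tf)\le h(Z)<\ep$. Since $Z$ is invariant, $\psi_j*\tf=E(\psi_j*f\,|\,Z)$. This is the best $Z$-measurable approximation to $\psi_j*f$ in $L_2$. Hence $\dist(f,\tf)^2\le\int d(q,\pi_f)^2<r^2$.
\end{proof}

\begin{lem} \label{lem:copy} Let $p:Z\to X$ be an extension. Let $f$ and $\tf$ be observables on $X$ and $Z$, with $\dist(f,\tf)<r$, and let $\cV$ be a neighborhood of $\law(\tf)$. Then there is an observable $f'$ on $X$ with $\law(f')\in\cV$ and $\dist(f,f')<r$.
\end{lem}

\begin{proof} Put $\phi_0(x,\om)=d(\pi_fx,\om)^2$, and let $\phi_1,\ldots,\phi_k$ be continuous functions of $\om$ whose integrals define a neighborhood of $\law(\tf)$ inside $\cV$. These functions are bounded, and are uniformly continuous in $\om$, uniformly in $x$. It is enough to find $f'$ for which each $\int_X\phi_i(x,\pi_{f'}x)\,dx$ is as close as we wish to
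\[
I_i=\int_Z\phi_i(pz,\pi_{\tf}z)\,dz .
\]

Let $S,T$ now refer to a cross-section of $X$. Fix a large compact $K\subset G$. Let $A\subset S$ have small positive measure, and let $n(s)$ be the first return time to $A$. For $s\in A$, put
\[
D_s=\bigcup_{0\le j<n(s)}C_{T^js}\,\al_j(s).
\]
Every $x\in X$ is uniquely of the form $gs$, with $s\in A$ and $g\in D_s$. A compact set meets only finitely many of the sets in (\ref{eq:cells}). So, if $\mu(A)$ is small enough, then $Kg\subset D_s$ for all $x=gs$ outside a set of arbitrarily small measure.

By (\ref{eq:product}), $I_i$ is the integral over $p^{-1}A$ of $\Phi_i(pz,\pi_{\tf}z)$, where
\[
\Phi_i(s,\om)=\int_{D_s}\phi_i(gs,g\om)\,d\la(g).
\]
The function $\Phi_i$ is continuous in $\om$, and is bounded by a multiple of the integrable function $\la(D_s)$. Replace $\pi_{\tf}z$ by the nearest point of a fine net $\om_1,\ldots,\om_l$ in $\Om$. By dominated convergence, $I_i$ is then close to
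\[
\sum_j\int_Ap_j(s)\Phi_i(s,\om_j)\,d\mu(s),
\]
where $p_j(s)$ is the conditional probability, given $pz=s$, that the nearest point is $\om_j$. The measure $\mu$ has no atoms. By the Dvoretzky--Wald--Wolfowitz form of Lyapunov's theorem \cite{DWW}, there is a partition $A_1,\ldots,A_l$ of $A$ such that these sums do not change, for any $i$, when each $p_j$ is replaced by the indicator of $A_j$.

Choose Borel representatives for the $\om_j$, and define $f'(gs)=\om_j(g)$ for $s\in A_j$ and $g\in D_s$. If $Kg\subset D_s$, then $\pi_{f'}(gs)$ agrees with $g\om_j$ on $K$. Thus $\int\phi_i(x,\pi_{f'}x)\,dx$ is close to $\sum_j\int_{A_j}\Phi_i(s,\om_j)\,d\mu$, and hence to $I_i$.
\end{proof}

\begin{thm} \label{thm:small} If $G$ is tame, then every free ergodic action $X$ has free factors of arbitrarily small entropy.
\end{thm}

\begin{proof} Let $Y$ be free and ergodic, with $h(Y)=0$, and let $\nu$ be the law of a one-to-one observable on $Y$. We claim that, for every $\ep>0$ and every neighborhood $\cU$ of $\nu$, there is an observable $f$ on $X$ with $\law(f)\in\cU$ and $h(f)\le\ep$.

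Choose a neighborhood $\cU'$ of $\nu$ and $r>0$ such that $\law(f_1)\in\cU'$ and $\dist(f,f_1)\le r$ imply $\law(f)\in\cU$. Apply Lemmas \ref{lem:good} and \ref{lem:copy} to the extension $Y\times X$. They give an observable $f_1$ on $X$ that is $r/2$-good and has its law in $\cU'$.

Suppose that $f_n$ is $2^{-n}r$-good, and let $\tf_n$ be as in the definition. By Lemma \ref{lem:good}, all observables whose law is close enough to $\law(\tf_n)$ are $2^{-n-1}r$-good. By Lemma \ref{lem:copy}, one of them, $f_{n+1}$, satisfies $\dist(f_n,f_{n+1})<2^{-n}r$. The sequence $f_n$ converges to an observable $f$, and $\law(f)\in\cU$.

We have $\dist(f,\tf_n)\to0$. If $P$ is regular for $\law(f)$, then $\pi_f$ and $\pi_{\tf_n}$ lie in the same part of $P$ with probability tending to $1$. By (\ref{eq:rokhlin}), $h(\law(f),P)\le\liminf_n h(\tf_n)\le\ep$. Now Lemma \ref{lem:semi} gives $h(f)\le\ep$, which proves the claim.

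For every $k\ge1$, apply the claim with $2^{-k}\ep$ and the set $\cU_k$ of Lemma \ref{lem:semi}. The factor generated by all the resulting observables is free, and its entropy is at most $\ep$.
\end{proof}

\section{Bernoulli Actions} \label{sec:bernoulli}

\begin{lem} \label{lem:values} For every $t\in[0,\infty]$ there is a Bernoulli action of entropy $t$. If $G$ is tame and $t>0$, it can be chosen to be free.
\end{lem}

\begin{proof} For $t=0$ take the trivial action, and for $t=\infty$ take $\Pi$. Let $0<t<\infty$.

Suppose that $G$ is tame. By Theorem \ref{thm:small}, $\Pi$ has free factors of arbitrarily small entropy. By Proposition \ref{prop:exchange}, their entropies are positive. Hence $t$ is a finite or countable sum of such entropies, with repetitions allowed. The product of the corresponding actions is a free factor of $\Pi\times\Pi\times\cdots\cong\Pi$, and has entropy $t$.

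If $G$ is not tame, then $G^0$ is compact by Proposition \ref{prop:connected}, so $G$ has a compact open subgroup $U$. Let $B$ be the action on independent labels of the cosets $Ug$, with a common finite distribution $\mathbf p$. It is a factor of $\Pi$, since the label of $Ug$ can be read from the height of the lowest point over $Ug$. For a free ergodic action $Y$, let $S$ be a Borel transversal for the $U$-orbits. All the cells are equal to $U$, and (\ref{eq:cells}) shows that $(Y\times B)_S$ is the product of $S$ with the Bernoulli shift of distribution $\mathbf p$. Thus $h(B)=H(\mathbf p)/\la(U)$, which can be any positive number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}] Choose a cross-section $S$ of $Y_0$, and a transformation $T$ of finite entropy that generates its relation. Apply the third part of Theorem \ref{thm:Z} to $X_S\to S$. The intermediate factor that it gives has the form $Y_S$, where $Y$ is a factor of $X$ that contains $Y_0$. We get that $h(Y|Y_0)<\ep$, and that $X_S$ is relatively Bernoulli over $Y_S$.

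The action $Y$ is free and ergodic, $Y_S$ is a cross-section for it, and $T_Y$ has finite entropy. Let $B$ be any Bernoulli action with $h(B)=h(X|Y)$; there is one by Lemma \ref{lem:values}. By Proposition \ref{prop:exchange}, $(Y\times B)_S$ is also relatively Bernoulli over $Y_S$, and it has the same relative entropy as $X_S$. So these two extensions of $Y_S$ are isomorphic. Therefore $X\cong Y\times B$ over $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}] By Proposition \ref{prop:connected}, $G$ is tame. For each $t\in(0,\infty]$, fix a free Bernoulli action $B_t$ of entropy $t$.

We begin with the second statement. We may assume that $\ep<h(X)$. By Theorem \ref{thm:small}, $X$ has a free factor $Y_0$ with $h(Y_0)<\ep/2$. Apply Theorem \ref{thm:relative} with $\ep/2$. By (\ref{eq:chain}), we get $X\cong Y\times B$, where $Y$ is free, $h(Y)<\ep$, and $t=h(B)>0$. By Proposition \ref{prop:exchange}, we can replace $B$ by $B_t$.

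For the first statement, let $B$ be a free Bernoulli action. Its entropy $t$ is positive, by Proposition \ref{prop:exchange}. Fix $0<a<t$. By the second statement, $B\cong Y\times B_b$, where $Y$ is free and $h(Y)<t-a$; if $t=\infty$, we take $h(Y)<1$. Then $b>a$. Proposition \ref{prop:exchange}, applied over $Y$, gives
\[
B\cong Y\times B_a\times B_{b-a}.
\]
The action $Y$ is a factor of $B$, so $Y\times B_{b-a}$ is Bernoulli. Its entropy is $t-a$. The same proposition, applied now over $B_a$, gives
\[
B\cong B_a\times B_{t-a}.
\]
The right hand side depends only on $t$ and $a$. Hence $B\cong B_t$. Actions of different entropies are not isomorphic.

The third statement follows at once from the second if $h(X)=\infty$. Otherwise, apply the second statement repeatedly, to write $X\cong Y_1\times B_{t_1}$, $Y_1\cong Y_2\times B_{t_2}$, and so on, with $h(Y_i)\to0$. We stop if some $Y_i$ has zero entropy. The factors $B_{t_i}$ are independent, and $\sum t_i=h(X)$. They generate a free Bernoulli factor of entropy $h(X)$, which is $B_{h(X)}$ by the first statement.
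\end{proof}

\section{A Group with One Free Bernoulli Action} \label{sec:collapse}

\subsection{The Group}

Define integers by
\[
\ell_0=1,\qquad d_n=(n+1)^{\ell_{n-1}},\qquad \ell_n=d_n\ell_{n-1}.
\]
Let $\La=\bigoplus_{n\ge1}\bZ/d_n\bZ$, and let $\La_n$ be the sum of the first $n$ summands, so that $|\La_n|=\ell_n$. The cosets of $\La_n$ are called the {\em blocks of level $n$}. A block of level $n\ge1$ is the union of $d_n$ blocks of level $n-1$, which we call its {\em children}.

In this section, $G$ is the group of all permutations of $\La$ that map blocks to blocks of the same level, with the topology of pointwise convergence. Let $G_n$ be the subgroup that preserves $\La_n$. It is open. It is compact, because it preserves all the finite sets $\La_m$ with $m\ge n$. An element that maps $0$ into $\La_n$ belongs to $G_n$, so $G=\bigcup_nG_n$.

Being a strictly increasing union of compact open subgroups, $G$ is locally compact, non-compact, unimodular, and amenable. It is also second countable and totally disconnected. We put $U=G_0$, and denote by $\Gamma_n$ the finite group of block-preserving permutations of $\La_n$. Restriction maps $G_n$ onto $\Gamma_n$.

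\begin{defn} An {\em ordering} is a choice of a linear order on the children of every block of positive level. We denote the compact $G$-space of orderings by $\cO$.
\end{defn}

Fix a reference ordering. For $o\in\cO$, there is a unique $\tau_n(o)\in\Gamma_n$ that carries the reference ordering of the blocks in $\La_n$ to $o$. We have $\tau_n(go)=g\tau_n(o)$ for $g\in G_n$. It follows that $G$ acts freely on $\cO$. It also follows that $\cO$ has exactly one invariant probability measure, under which each $\tau_n$ is uniformly distributed.

Let $X$ be an action of $G$, and let $f$ be a $U$-invariant function on $X$. For $x\in X$, define a function $f_x$ on $\La$ by
\[
f_x(g0)=f(g^{-1}x).
\]
Then $f_{gx}=f_x\circ g^{-1}$.

\begin{lem} \label{lem:order} Every free action $X$ has $\cO$ as a factor.
\end{lem}

\begin{proof} Since $U$ is compact, there is a Borel function $f:X\to[0,1]$ whose level sets are the $U$-orbits. By freeness, $f_x$ is one-to-one. Order the children of each block by the minimum of $f_x$ on them. This defines an equivariant Borel map to $\cO$, which must carry the measure of $X$ to the unique invariant measure.
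\end{proof}

\subsection{Sorting}

\begin{lem} \label{lem:sort} Let $B$ be a factor of $\Pi$, and let $o:B\to\cO$ be an equivariant Borel map. Let $f$ be a $U$-invariant Borel function on $B$ with finitely many values, let $k\ge1$, and let $\ep>0$. Then there are $n>k$ and an equivariant Borel map $o':B\to\cO$ such that
\begin{enumerate}
\item $o'(x)$ and $o(x)$ agree on all blocks of level at most $k$.
\item Outside a set of measure less than $\ep$, the function $f(x)$ is equal to a function of $\tau_n(o'(x))$.
\end{enumerate}
\end{lem}

\begin{proof} Let $\phi(x)=f_x\circ\tau_k(o(x))$. This is the word formed by the values of $f_x$ on $\La_k$, read in the order $o(x)$. The function $\phi$ takes values in a finite set $A$. It is $G_k$-invariant, so $\phi_x$ is constant on every block of level $k$. The pair $(\phi(x),\tau_k(o(x)))$ determines $f(x)$. It is therefore enough to prove the lemma with $\phi$ in place of $f$ in the second statement.

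Regard $\phi$ as a function on $\Pi$. The sigma-algebras generated by the points in $G_m\times[0,\infty)$ are $U$-invariant, and they increase to the whole sigma-algebra. So, for some $m$, there is a $U$-invariant function $\phi':\Pi\to A$ that depends only on these points, and differs from $\phi$ with probability less than $\ep/2$.

Let $n>\max(m,k)$, and let $g_1,\ldots,g_{d_n}\in G_n$ be the translations by the elements of $\bZ/d_n\bZ$. The restriction of $\phi'_x\circ g_i$ to $\La_{n-1}$ depends only on the points of $x$ over the coset $G_{n-1}g_i^{-1}$. These cosets are disjoint. So the children of $\La_n$ carry $d_n$ independent and identically distributed words, which belong to a set of size $|A|^{\ell_{n-1}}$.

By the Cauchy--Schwarz inequality, the expected total variation distance between the empirical distribution of these words and their true distribution is at most $\eta/2$, where
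\[
\eta=\Big(\frac{|A|^{\ell_{n-1}}}{d_n}\Big)^{1/2}=\Big(\frac{|A|}{n+1}\Big)^{\ell_{n-1}/2}.
\]
Choose $n$ so large that $\eta<\ep/2$.

Denote the normalized Hamming distance on $A^{\La_n}$ by $\bar d$. If $x$ and $x'$ are independent, then by permuting the children of $\La_n$ we can match the words of $\phi'_x$ with those of $\phi'_{x'}$, except for an expected proportion of at most $\eta$. Fix a suitable $x'$, and let $w$ be the restriction of $\phi'_{x'}$ to $\La_n$. The expectation of $\bar d(\phi_x,\phi'_x)$ is less than $\ep/2$, so
\begin{equation} \label{eq:sort}
\int_B\min_{\tau\in\Gamma_n}\bar d(\phi_x\circ\tau,w)\,dx<\ep .
\end{equation}
Note that the integrand is a function on $B$.

Since $\phi_x$ is constant on the blocks of level $k$, the minimum is attained by some $\tau$ that carries the reference ordering to an ordering that agrees with $o(x)$ up to level $k$. Among these minimizers, let $\tau(x)$ be the one for which $\tau_n(o(x))^{-1}\tau$ comes first in a fixed enumeration of $\Gamma_n$. Then $\tau(gx)=g\tau(x)$ for $g\in G_n$.

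Define $o'(x)$ inside $\La_n$ by $\tau_n(o'(x))=\tau(x)$. Extend it by equivariance to the inside of all the blocks of level $n$, and let it agree with $o(x)$ on the blocks of higher level. The first statement holds. For the second, the probability that
\[
\phi_x(v)\neq w(\tau(x)^{-1}v)
\]
does not depend on $v\in\La_n$, because $G_n$ is transitive on $\La_n$. Its average over $v$ is the left hand side of (\ref{eq:sort}). Taking $v=0$, we get that $\phi(x)=w(\tau(x)^{-1}0)$ outside a set of measure less than $\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}] Let $B$ be a free factor of $\Pi$. We show that $B\cong\cO$. Let $f_1,f_2,\ldots$ be $U$-invariant Borel functions on $B$, each with finitely many values, that separate the $U$-orbits. We list each function infinitely many times.

Start with $k_1=1$ and a map $o_1:B\to\cO$ given by Lemma \ref{lem:order}. Apply Lemma \ref{lem:sort} to $o_j$, $f_j$, $k_j$, and $\ep=2^{-j}$, and denote the resulting $o'$ and $n$ by $o_{j+1}$ and $k_{j+1}$. The order on each block changes only finitely many times, so $o_j$ converges to an equivariant map $o:B\to\cO$.

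The map $o$ agrees with $o_{j+1}$ up to level $k_{j+1}$. So $f_j$ is equal to a function of $o$ outside a set of measure less than $2^{-j}$. Since each function is repeated infinitely often, all the $f_j$ are measurable with respect to $o$.

It follows that, on a set of full measure, $o(x)=o(x')$ implies $x'=ux$ for some $u\in U$. Then $u$ fixes $o(x)$, so $u=1$. Hence $o$ is an isomorphism.

In particular, $\Pi\cong\cO$, which proves the first statement. The second is now Lemma \ref{lem:order}.
\end{proof}

\section{Concluding Remarks} \label{sec:remarks}

Theorems \ref{thm:collapse} and \ref{thm:tame} do not cover all unimodular amenable groups. The remaining groups have a compact open subgroup and are not tame. An example is $\mathbb T^2\rtimes\bZ$, where $\bZ$ acts by a hyperbolic matrix. Theorem \ref{thm:relative} holds for all of them, and \cite{OW} applies to those that have good entropy theory. We do not know whether, for every such group, the free Bernoulli actions are either classified by a one-parameter entropy or all isomorphic.

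The group of Section \ref{sec:collapse} is not compactly generated, and the proof uses larger and larger compact subgroups to absorb the information in a partition. We do not know whether Theorem \ref{thm:collapse} can hold for a compactly generated unimodular amenable group.

\begin{thebibliography}{DWW}

\bibitem[Au]{Au} T. Austin, Measure concentration and the weak Pinsker property, Publ. Math. IH\'ES 128 (2018), 1--119.

\bibitem[Av]{Av} N. Avni, Entropy theory for cross-sections, Geom. Funct. Anal. 19 (2010), 1515--1538.

\bibitem[BW]{BW} M. A. Berger and Y. Wang, Bounded semigroups of matrices, Linear Algebra Appl. 166 (1992), 21--27.

\bibitem[Bo]{Bo} L. Bowen, Every countably infinite group is almost Ornstein, Contemp. Math. 567 (2012), 67--78.

\bibitem[BHI]{BHI} L. Bowen, D. Hoff, and A. Ioana, von Neumann's problem and extensions of non-amenable equivalence relations, Groups Geom. Dyn. 12 (2018), 399--448.

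\bibitem[CFW]{CFW} A. Connes, J. Feldman, and B. Weiss, An amenable equivalence relation is generated by a single transformation, Ergodic Theory Dynam. Systems 1 (1981), 431--450.

\bibitem[Da]{Da} A. I. Danilenko, Entropy theory from the orbital point of view, Monatsh. Math. 134 (2001), 121--141.

\bibitem[DWW]{DWW} A. Dvoretzky, A. Wald, and J. Wolfowitz, Relations among certain ranges of vector measures, Pacific J. Math. 1 (1951), 59--74.

\bibitem[Fi]{Fi} A. Fieldsteel, Stability of the weak Pinsker property for flows, Ergodic Theory Dynam. Systems 4 (1984), 381--390.

\bibitem[Gu]{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem[He]{He} D. Heicklen, Bernoullis are standard when entropy is not an obstruction, Israel J. Math. 107 (1998), 141--155.

\bibitem[Je]{Je} J. W. Jenkins, Growth of connected locally compact groups, J. Funct. Anal. 12 (1973), 113--127.

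\bibitem[Ki]{Ki} J. C. Kieffer, A simple development of the Thouvenot relative isomorphism theory, Ann. Probab. 12 (1984), 204--211.

\bibitem[KPV]{KPV} D. Kyed, H. D. Petersen, and S. Vaes, $L^2$-Betti numbers of locally compact groups and their cross section equivalence relations, Trans. Amer. Math. Soc. 367 (2015), 4917--4956.

\bibitem[Or]{Or} D. S. Ornstein, Ergodic Theory, Randomness, and Dynamical Systems, Yale University Press, 1974.

\bibitem[OW]{OW} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, J. Analyse Math. 48 (1987), 1--141.

\bibitem[RW]{RW} D. J. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, Ann. of Math. 151 (2000), 1119--1150.

\bibitem[Se]{Se} B. Seward, Bernoulli shifts with bases of equal entropy are isomorphic, J. Mod. Dyn. 18 (2022), 345--362.

\bibitem[Th]{Th} J.-P. Thouvenot, Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli, Israel J. Math. 21 (1975), 177--207.

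\bibitem[Ve]{Ve} A. M. Vershik, Theory of decreasing sequences of measurable partitions, St. Petersburg Math. J. 6 (1995), 705--761.

\bibitem[Wi]{Wi} A. Wilkens, Isomorphisms of Poisson systems over locally compact groups, arXiv preprint.

\end{thebibliography}

\end{document}
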